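\documentclass{amsart}
\usepackage{amssymb, amsmath}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bS}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\bR}{\mathbf R}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fX}{\mathfrak X}
\newcommand{\Cyc}{\mathcal Cyc}
\newcommand{\Gauge}{\mathcal Gauge}
\newcommand{\Pris}{\widehat{\Delta}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TP}{TP}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Syn}{Syn}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
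\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{An algebraic model for cyclotomic spectra over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Cyclotomic spectra, topological cyclic homology, prismatic $F$-gauges, Adams operations, algebraic models}

\begin{abstract}
We prove that for every prime $p\geq 5$, the homotopy category of $p$-complete cyclotomic $\THH(\Z)$-modules is equivalent, as a triangulated category, to a derived category of periodic prismatic $F$-gauges. Consequently every associative ring has a functorial $F$-gauge from which its groups $\TC_*$ and $\TR^r_*$ are obtained, in all degrees, by homological algebra. We interpret this as an algebraic model for $\TR$ in mixed characteristic. The equivalence extends to homotopy $(2p-7)$-categories. There is no algebraic model for the homotopy $(2p+1)$-category, and none at all for $p=2$.
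\end{abstract}

\maketitle

\section{Introduction}

The algebraic $K$-theory of a ring $A$ is usually approached through its topological Hochschild homology $\THH(A)$. This is a cyclotomic spectrum, and the invariants $\TR^r(A)$ and $\TC(A)$ which receive the trace are extracted from the cyclotomic structure. Although the input is a discrete ring, every step of the construction takes place over the sphere spectrum.

There have been several attempts to bring the construction back to homological algebra. Kaledin proposed viewing cyclotomic structures as filtered Dieudonn\'e modules, and $\TC$ as their syntomic cohomology \cite{KaledinICM}. Blumberg, Gerhardt, Hill, and Lawson used norms of Green functors to build a twisted Hochschild complex with a cyclotomic structure, and from it an algebraic version of $\TR$ \cite{BGHL}. They found that it gives the right answer for $\F_p$, and they pointed to Kaledin's Hochschild--Witt complex \cite{KaledinHW} as a conjectural algebraic model for $\TR$. Mao has since described Kaledin's complex in terms of norms and proved that it computes $\TR$ for all associative $\F_p$-algebras \cite{Mao}.

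This leaves the question of whether there is an algebraic model for arbitrary rings. The evident candidate fails. The norm of $\Z$ is the Burnside Green functor, so the twisted Hochschild homology of $\Z$ is concentrated in degree zero, while $\THH(\Z)$ is not. In fact no model can be correct at the level of spectra, because $\TC(\Z)$ detects the image of $J$. In this paper we show that for $p\geq 5$ there is nevertheless a model which is correct at the level of homotopy categories. It covers all cyclotomic modules over $\THH(\Z)$, with no hypothesis of finiteness or connectivity.

Fix a prime $p$. Throughout, $\THH$ and its relatives are $p$-completed. Following \cite{NS}, let $\Cyc$ be the $\infty$-category of $p$-complete $\THH(\Z)$-modules $M$ in spectra with an action of the circle $\T$, equipped with an equivariant module map
\[
M\to TM:=(M^{tC_p})^\wedge_p.
\]
Here $TM$ is a module by means of the Frobenius of $\THH(\Z)$ and the identification $\T\cong\T/C_p$. We have $\TC(M)=\map_{\Cyc}(\THH(\Z),M)$.

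On the algebraic side, let $S^\bullet$ be the completed \v Cech nerve of $\Z_p\to\Z_p[p^{1/p^\infty}]^\wedge_p$. The Nygaard filtration on prismatic cohomology gives a cosimplicial graded ring
\[
\cO^\bullet=\bigoplus_{i\in\Z}\cN^{\geq i}\Pris_{S^\bullet}\{i\}[2i].
\]
A \emph{periodic $F$-gauge} is a complete dg module over $\cO^0$ with descent data and a Frobenius; see Definition~\ref{def:gauge}. These form a $\Z_p$-linear dg category $\Gauge$, and the \emph{syntomic complex} of a gauge $N$ is $\Syn(N)=\map(\cO,N)$.

Write $h_k$ for the homotopy $k$-category, obtained by replacing each mapping space by its $(k-1)$-truncation. In Section~\ref{sec:comparison} we prove our main result.

\begin{theorem}\label{thm:main}
For $p\geq 5$ there is an equivalence
\[
\theta\colon h_{2p-7}\Cyc\xrightarrow{\ \simeq\ }h_{2p-7}\Gauge.
\]
It takes $\THH(\Z)$ to $\cO$, and the induced equivalence of homotopy categories is triangulated.
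\end{theorem}

This suggests a definition of prismatic cohomology for noncommutative rings.

\begin{definition}
Let $p\geq5$, and let $A$ be an associative ring or, more generally, a small dg category over $\Z$. The \emph{$F$-gauge of $A$} is $\cH(A):=\theta\THH(A)$.
\end{definition}

For instance, $A$ may be the category of perfect modules over a Green functor for any finite group. The functor $\cH$ is Morita invariant and takes localization sequences to exact triangles. Section~\ref{sec:applications} establishes its other basic properties.

\begin{theorem}\label{thm:properties}
Let $p\geq 5$.
\begin{enumerate}
\item For every $A$ there is a natural isomorphism $\TC_*(A)\cong H_*\Syn(\cH(A))$.
\item There are explicit dg functors $tr^r$ from gauges to chain complexes such that, for every ring $A$, we have natural isomorphisms
\[
\TR^r_*(A)\cong H_*\,tr^r(\cH(A)),
\]
compatible with Restriction and Frobenius.
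\item If $A$ is a smooth commutative $\Z$-algebra of relative dimension at most $2p-8$, then $\cH(A)$ is the periodic gauge formed by the Nygaard filtered prismatic cohomology of $A$.
\item If $p\geq 7$, then $\cH(A\otimes^{L}_{\Z}B)\cong\cH(A)\otimes\cH(B)$, naturally in $A$ and $B$.
\end{enumerate}
\end{theorem}

By McCarthy's theorem \cite{McCarthy}, it follows that for a nilpotent ideal $\mathfrak a$ in any ring $A$, the groups $K_*(A,\mathfrak a;\Z_p)$ are the homology of the syntomic complex of the fiber of $\cH(A)\to\cH(A/\mathfrak a)$.

The range in Theorem~\ref{thm:main} is optimal up to an additive constant, as we show in Section~\ref{sec:sharp}.

\begin{proposition}\label{prop:sharp}
Let $\mathcal D$ be a $\Z$-linear stable $\infty$-category. If $p$ is odd, then $h_{2p+1}\Cyc$ is not equivalent to $h_{2p+1}\mathcal D$. If $p=2$, then there is no triangulated equivalence between $h_1\Cyc$ and $h_1\mathcal D$.
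\end{proposition}

Theorem~\ref{thm:main} is an algebraicity theorem of the kind proposed by Franke for chromatic homotopy theory \cite{Franke} and proved there by Pstr\k{a}gowski and Patchkoria--Pstr\k{a}gowski \cite{Pst,PP}. Their results concern homology theories which are sparse and have finite homological dimension. The rings $\cO^q$ are not sparse, and a cyclotomic structure involves the Tate construction, which does not preserve colimits. We deal with these two points as follows.

First, we use the Adams operations of Bhatt--Morrow--Scholze \cite{BMS} in place of sparseness. They do not act on $\THH(A)$ when $A$ is noncommutative. They do act on the diagram of commutative ring spectra from which $\Cyc$ is built, and they force its Whitehead filtration to split in every window of length $2p-2$. Second, we prove that the groups which control cyclotomic Frobenius maps are concentrated in five consecutive homological degrees, for all modules at once. Obstruction theory then shows that one such window determines $h_{2p-7}\Cyc$.

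Several ingredients come from earlier work. The obstruction theory is that of Goerss and Hopkins, in the form given by Pstr\k{a}gowski--VanKoughnett \cite{PV} and Barkan \cite{Barkan}; the strategy of comparing two filtered deformations to finite order is Barkan's. Barthel--Schlank--Stapleton used an action of $\F_p^\times$ to prove formality of a cosimplicial ring spectrum \cite{BSS}. Aamb\o\ used local duality to treat a category of complete objects \cite{Aambo}. The relation between cyclotomic spectra and the $F$-gauges of Drinfeld and Bhatt--Lurie \cite{Bhatt} has been studied by Antieau--Riggenbach \cite{AR} and in \cite{Report}, where the two appear as the generic and special fibers of a deformation. Our theorem says that the generic fiber and the periodic version of the special fiber have the same homotopy category.

We note three limitations. The case $p=3$ remains open. We do not claim that $\theta$ is coherently monoidal. Finally, $\theta$ is constructed by obstruction theory, so we do not obtain a formula for $\cH(A)$ as a bar construction on $A$.

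\section{Periodic $F$-gauges}\label{sec:gauges}

In this section we define the algebraic category, together with its topological counterpart. We use homological grading. We restrict cosimplicial objects to their coface maps, which changes neither totalizations nor categories of descent data. A module over a cosimplicial ring is \emph{cartesian} if every coface becomes an equivalence after extension of scalars. For complete modules, extension of scalars is completed. If $M$ is cartesian and $N$ is any module, then $\map(M,N)=\Tot\map(M^\bullet,N^\bullet)$.

\subsection{The descent diagram}

Let $S=\Z_p[p^{1/p^\infty}]^\wedge_p$, and let $S^q$ be its $(q+1)$-fold completed tensor power. Put
\[
E^q=\THH(S^q),\qquad R^q=\TC^-(S^q),\qquad P^q=\TP(S^q),\qquad \cO^q=\pi_*R^q.
\]
There are two maps of cosimplicial commutative ring spectra $\can,\varphi\colon R^\bullet\to P^\bullet$. The ring $S$ is perfectoid and each $S^q$ is quasiregular semiperfectoid, so we have the following facts from \cite[Theorem 1.12, \S\S6--7]{BMS}.
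\begin{itemize}
\item The spectra $E^q$, $R^q$, and $P^q$ are even, and $\cO^q_{2i}=\cN^{\geq i}\Pris_{S^q}\{i\}$.
\item We have $\cO^0=A_{\inf}(S)[u,t]/(ut-\xi)$ with $|u|=2$ and $|t|=-2$. The element $\varphi(u)$ is a unit. Also $\varphi(t)=\tilde\xi t$, where the image of $\tilde\xi\in A_{\inf}(S)$ in $S$ is $p$ times a unit.
\item The ring $\cO^q$ is $t$-adically complete, $t$ is a nonzerodivisor, and $\pi_*E^q=\cO^q/t$. The map $\can$ identifies $\pi_*P^q$ with $\cO^q[t^{-1}]$ and is bijective in degree zero.
\end{itemize}
These graded rings and maps have algebraic constructions which do not involve $\THH$ \cite{BS,BL}.

The next lemma is a form of the computations in \cite{KN,LW}. Recall that a map of commutative algebras is \emph{descendable} if its target generates all modules as a thick tensor ideal. Modules satisfy descent along such a map \cite[\S3.3]{Mathew}.

\begin{lemma}\label{lem:algebroid}
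Let $Q^\bullet=\cO^\bullet/(p,t)$.
\begin{enumerate}
\item After forgetting circle actions, $\THH(\Z)\to E^0$ is descendable in $p$-complete spectra. Its \v Cech nerve is $E^\bullet$.
\item The sequence $(t,p)$ is regular in each $\cO^q$, and the cofaces of $Q^\bullet$ are flat.
\item Cartesian graded $Q^\bullet$-modules are equivalent to graded $\F_p[u]$-modules $N$ with a locally nilpotent operator $\nabla$ of degree $-2$, satisfying the Leibniz rule for a fixed derivation of $\F_p[u]$. The totalization is computed by the two-term complex $\nabla\colon N\to N$.
\end{enumerate}
\end{lemma}

\begin{proof}
All tensor products of spectra in this proof are $p$-completed. Let $E=\THH(\Z/\bS[z])$, where $z\mapsto p$. By \cite[\S11]{BMS}, we have $\pi_*E=\Z_p[u]$ and
\[
E^0\simeq E\otimes_{\bS[z]}\bS[z^{1/p^\infty}].
\]
Nonequivariantly, $\THH(\Z)$ is a commutative algebra over $H=\Z\otimes\THH(\bS[z])=\HH(\Z[z])$, and $E=\THH(\Z)\otimes_H\Z[z]$. The fiber of $H\to\Z[z]$ is $\Sigma\Z[z]$, so the fiber of $\THH(\Z)\to E$ is $\Sigma E$. Since $E$ is a retract of $E^0$, this proves descendability. The \v Cech nerve is $E^\bullet$ because $\THH$ preserves pushouts of commutative ring spectra.

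The homotopy of $\Z[z]\otimes_H\Z[z]$ is a divided power Hopf algebra on a primitive class $x$ of degree $2$. Hence $E\otimes_{\THH(\Z)}E$ is a completed free $E$-module on even generators. It follows that the same is true of $E^{q+1}$ over $E^q$ along any coface. As $\pi_*E^0=S[u]$ has no $p$-torsion, this gives (2).

It also shows that the mod $p$ Hopf algebroid of $E$ is the one associated to a coaction of $\F_p\langle x\rangle$ on $\F_p[u]$. The Hopf algebroid $Q^\bullet$ is its base change along the faithfully flat map $\F_p[u]\to(S/p)[u]$, so the two have the same comodules and the same cohomology. A coaction of $\F_p\langle x\rangle$ has the form $n\mapsto\sum_k\nabla^k(n)\otimes x^{[k]}$ for a unique locally nilpotent $\nabla$. Finally, $d/dx\colon\F_p\langle x\rangle\to\F_p\langle x\rangle$ is a cofree resolution of $\F_p$, which gives the last claim.
\end{proof}

We view $t$ and $\tilde\xi$ as elements of $\cO^q$ by choosing a vertex $[0]\to[q]$. The ideals
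\[
\ft^q=(t)\qquad\text{and}\qquad I^q=(\tilde\xi)
\]
do not depend on this choice. Indeed, the first is the kernel of $\cO^q\to\pi_*E^q$, and the second is generated by the degree zero part of $\varphi(\ft^q)\cO^q[t^{-1}]$. The element $\tilde\xi$ is a nonzerodivisor modulo $t$, and hence in $\cO^q$. Therefore $\ft$ and $I$ are invertible cartesian $\cO^\bullet$-modules, and
\begin{equation}\label{eq:lines}
\varphi^*\ft\cong\can^*I.
\end{equation}
From now on we usually omit the cosimplicial index, and $\ft^k$ denotes a tensor power.

\subsection{Complete and torsion gauges}

Let $\bR^{\tp}$ be the diagram $R^\bullet\rightrightarrows P^\bullet$. Let $\bR^{\alg}$ be the diagram $\cO^\bullet\rightrightarrows\cO^\bullet[t^{-1}]$ of its homotopy rings, viewed as dg rings with zero differential. We write $\bR=(R\rightrightarrows P)$ when a statement applies to either diagram.

\begin{definition}\label{def:gauge}
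Let $\cB(\bR)$ be the $\infty$-category of cartesian $(p,t)$-complete $R$-modules. Let $\cG(\bR)$ be the $\infty$-category of objects $N\in\cB(\bR)$ equipped with a map of $P$-modules
\[
\varphi^*N\to(\can^*N)^\wedge,
\]
where the completion is at $(p,\tilde\xi)$. The category of \emph{periodic $F$-gauges} is $\Gauge:=\cG(\bR^{\alg})$.
\end{definition}

Thus $\Syn(N)$ is the fiber of $\varphi-\can\colon\Tot N\to\Tot(\can^*N)^\wedge$.

\begin{remark}
The definition differs from that of \cite{Bhatt} in three ways. We use Nygaard completed rings, we do not require the Frobenius to be invertible, and the twist $\{1\}[2]$ is trivialized. We will not need any results about the stacks used there.
\end{remark}

Completed extension of scalars is not exact, so it will be better to work with torsion modules. A module is \emph{torsion} if each element of its homotopy is killed by a power of $(p,t)$. Let $\Gamma$ denote local cohomology at $(p,t)$, and set
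\[
LX:=\can^*(X^\wedge_t)=X^\wedge_t[t^{-1}].
\]
Note that $LX$ need not be cartesian when $X$ is.

\begin{lemma}\label{lem:torsion}
The functor $\Gamma$ identifies $\cB(\bR)$ with the category of cartesian torsion $R$-modules $X$. It identifies $\cG(\bR)$ with the category of such modules equipped with a map $\varphi^*X\to LX$.
\end{lemma}

\begin{proof}
The first statement is the equivalence between complete and torsion modules \cite{DG}, which commutes with extension of scalars. The module $\varphi^*\Gamma N$ is the local cohomology of $\varphi^*N$ at $(p,\tilde\xi)$. Hence maps $\varphi^*N\to(\can^*N)^\wedge$ correspond to maps $\varphi^*\Gamma N\to\can^*N$. The map $(\Gamma N)^\wedge_t\to N^\wedge_t=N$ is an equivalence modulo $p$, and $\varphi^*\Gamma N$ is $p$-power torsion. We may therefore replace $\can^*N$ by $L\Gamma N$.
\end{proof}

\section{Homological algebra of torsion gauges}\label{sec:homological}

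We now prove the bounds on which the rest of the paper depends. In this section we work with complexes of graded $\cO^\bullet$-modules, and all functors are derived. Connectivity refers to the homological degree, and not to the internal grading.

A discrete torsion module over $\cO^q$ has an increasing filtration by $Q^q$-modules. By Lemma~\ref{lem:algebroid}(2), extension of scalars along a coface is therefore exact on torsion modules. Hence the discrete cartesian torsion modules form an abelian category $\cA$, and the homology of a bounded cartesian torsion complex lies in $\cA$.

\begin{lemma}\label{lem:tot}
For $N\in\cA$, the complex $LN$ lies in degrees $[0,1]$, and both $\Tot N$ and $\Tot LN$ are $(-1)$-connective.
\end{lemma}

\begin{proof}
Completion at one element has amplitude $[0,1]$, and inverting $t$ is exact. This gives the first claim.

The annihilators of the powers of $(p,t)$ filter $N$ by subobjects whose successive quotients are $Q$-modules. Cosimplicial cohomology commutes with filtered colimits, so the bound on $\Tot N$ follows from Lemma~\ref{lem:algebroid}(3).

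The completion $N^\wedge_t$ is the limit of a tower with layers $N\otimes\ft^k/\ft^{k+1}$. These have homology in $\cA$, in degrees $0$ and $1$. So $\Tot N^\wedge_t$ is the limit of a tower with $(-1)$-connective layers. The maps in that tower are surjective on $H_{-1}$, so the limit is $(-1)$-connective. Finally,
\[
LN=\colim_j\,(N\otimes\ft^{-j})^\wedge_t.
\]
All terms lie in degrees $[0,1]$, so $\Tot$ commutes with this colimit.
\end{proof}

\begin{lemma}\label{lem:test}
Every object of $\cA$ has a continuous well-ordered filtration whose successive quotients are, up to a shift of the internal grading, of the form $Q$ or $Q/u^j$, where $j\geq1$ and $\nabla u^j=0$.
\end{lemma}

\begin{proof}
It suffices to find one such subobject in a nonzero $N\in\cA$. The annihilator of $(p,t)$ in $N$ is nonzero, so we may assume that $N$ is a $Q$-module. Use the description in Lemma~\ref{lem:algebroid}(3). As $\nabla$ is locally nilpotent, it kills a nonzero homogeneous element. This element generates a quotient of $\F_p[u]$ by a homogeneous $\nabla$-stable ideal. If the ideal is $(u^j)$, then $\nabla u^j=0$ because $\nabla$ lowers degree.
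\end{proof}

\begin{proposition}\label{prop:bounds}
For all $M,N\in\cA$, the complex $\RHom(M,N)$ lies in degrees $[-4,0]$, and the complex $\RHom(\varphi^*M,LN)$ lies in degrees $[-3,1]$.
\end{proposition}

\begin{proof}
The upper bounds hold because the sources are connective and the targets are $0$- and $1$-truncated. For the lower bounds, we may assume that $M$ is $Q$ or $Q/u^j$. Indeed, once these cases are known, a null-homotopy can be constructed by transfinite induction along the filtration of Lemma~\ref{lem:test}.

The Koszul complex resolves $Q$ by sums of $\cO$ and $\ft$, placed in degrees $0$, $1$, and $2$. For an invertible cartesian module $\mathcal L$ we have
\[
\RHom(\mathcal L,N)=\Tot(N\otimes\mathcal L^{-1}),\qquad
\RHom(\can^*\mathcal L,LN)=\Tot L(N\otimes\mathcal L^{-1}).
\]
Both are $(-1)$-connective by Lemma~\ref{lem:tot}. In view of \eqref{eq:lines}, it follows that $\RHom(Q,N)$ and $\RHom(\varphi^*Q,LN)$ are $(-3)$-connective.

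The object $Q/u^j$ is the cone of a map between shifts of $Q$, so $\RHom(Q/u^j,N)$ is $(-4)$-connective. Since $\varphi(u)$ is a unit, $\varphi^*(Q/u^j)$ vanishes in cosimplicial degree zero. It is cartesian, so it vanishes.
\end{proof}

\section{Filtered gauges}\label{sec:filtered}

In this section we show that a truncation of $\cG(\bR)$ depends only on a finite window of the Whitehead filtration of $\bR$. For the underlying modules, this is the argument of \cite{PV,Barkan}. We give the details, since we also have to keep track of the Frobenius.

\subsection{Stages}

We regard filtered spectra as graded modules over $U_\infty=\bS_p[\tau]$, where $\tau$ has weight $-1$. Write $X(j)_i=X_{i-j}$, so that $\tau$ is a map $X(-1)\to X$. The \emph{realization} of $X$ is $|X|=\colim_{i\to-\infty}X_i$. Discarding the weights $\leq-n$ gives commutative $U_\infty$-algebras $U_n=U_\infty/\tau^n$.

We say that a graded spectrum $X$ \emph{lies in degrees $[a,b]$} if the homotopy of each $X_i$ lies in degrees $[i+a,i+b]$. We use the words connective, truncated, and bounded in the same sense. Thus the twist $(-1)$ raises degrees by one. The Whitehead tower $(\nu N)_i=N_{\geq i}$ is a lax symmetric monoidal functor of $N$. Its image consists of the connective $X$ for which $X/\tau$ lies in degree zero.

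For $1\leq n\leq\infty$, let $\bR_n=\nu\bR\otimes_{U_\infty}U_n$. Modules over $R_1$ are the complexes of Section~\ref{sec:homological}. We give $t$ weight $-2$ and define $\Gamma$ and $L$ as before. The functor $L$ takes objects in degrees $[a,b]$ to objects in degrees $[a,b+1]$, and it commutes with reduction modulo $\tau^n$.

\begin{definition}
Let $\cB_n$ be the $\infty$-category of cartesian torsion $R_n$-modules. For $w\geq1$, let $\cG^w_n$ be the $\infty$-category of objects $X\in\cB_n$ with a map
\[
\varphi^*X\to LX(w).
\]
An object $X$ of either category has \emph{amplitude $[a,b]$} if it is $a$-connective and $\bar X=X\otimes_{U_n}U_1$ lies in degrees $[a,b]$. A \emph{stage} is an object of amplitude $[0,0]$.
\end{definition}

The twist by $w$ compensates for the failure of $L$ to be $t$-exact. The mapping spectra in $\cG^w_n$ are given by
\begin{equation}\label{eq:maps}
\fib\big(\map_{\cB_n}(X,Y)\to\map(\varphi^*X,LY(w))\big).
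\end{equation}
Using Lemma~\ref{lem:torsion} and the natural map $|LX|\to L|X|$, we obtain a realization functor $\cG^w_\infty\to\cG(\bR)$.

\begin{lemma}\label{lem:estimates}
Let $X\in\cB_\infty$ be a stage, and let $Y\in\cB_\infty$ have amplitude $[c,d]$.
\begin{enumerate}
\item The spectrum $\map(X,Y)$ is $(c-4)$-connective, and $\map(\varphi^*X,LY)$ is $(c-3)$-connective.
\item The cofiber of $\map(X,Y)\to\map(|X|,|Y|)$ is $(d-1)$-truncated. The cofiber of $\map(\varphi^*X,LY)\to\map(\varphi^*|X|,L|Y|)$ is $d$-truncated.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Y$ and $LY$ are bounded below, they are the limits of their $\tau$-adic towers. The layers are $\bar Y(-n)$ and $L\bar Y(-n)$ for $n\geq0$. The object $\bar Y(-n)$ is a finite extension of objects of $\cA$ placed in degrees $\geq c+n$. Maps from $X$ to an $R_1$-module are the same as $R_1$-linear maps from $\bar X\in\cA$, and similarly for $\varphi^*X$. So (1) follows from Proposition~\ref{prop:bounds}.

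For (2), let $W$ be a filtered module such that $W/\tau$ is $b$-truncated. The cofiber $K_W$ of $W\to W[\tau^{-1}]$ has an increasing filtration with layers $(W/\tau)(j)$ for $j\geq1$, so it is $(b-1)$-truncated. Maps from a connective module to $K_W$ therefore form a $(b-1)$-truncated spectrum. Maps to $W[\tau^{-1}]$ are the same as maps between realizations. We apply this to $W=Y$ with $b=d$, and to $W=LY$ with $b=d+1$.

It remains to check that $|LY|\simeq L|Y|$. The object $LK_Y$ is bounded above, so its realization is zero. Hence $|LY|\simeq|L(Y[\tau^{-1}])|$, and $L(Y[\tau^{-1}])$ is the constant tower on $L|Y|$.
\end{proof}

\begin{proposition}\label{prop:realize}
Realization identifies the stages in $\cB_\infty$ with $\cB(\bR)$, and the stages in $\cG^1_\infty$ with $\cG(\bR)$. If $X\in\cG^w_\infty$ is a stage and $Y\in\cG^w_\infty$ has amplitude $[-e,0]$, then $\Map(X,Y)\simeq\Map(|X|,|Y|)$.
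\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:estimates}(2) to $Y$ and to $Y(w)$. It shows that realization is an equivalence on the underlying spaces of both terms of \eqref{eq:maps}. This proves the last claim and both statements of full faithfulness. It also shows that for a stage $X$, every map $\varphi^*|X|\to L|X|$ comes from a map $\varphi^*X\to LX(1)$.

It remains to see that $\nu N$ is cartesian when $N$ is a cartesian torsion $R$-module. The extension of scalars of $\nu N^q$ along a coface is connective. Modulo $\tau$ it is the derived extension of scalars of the torsion module $\pi_*N^q$, which is discrete. So it is the Whitehead tower of its realization $N^{q+1}$.
\end{proof}

\subsection{Reduction modulo a power of $\tau$}

\begin{lemma}\label{lem:lift}
For $n\geq3$, every stage in $\cB_n$ is the reduction of a stage in $\cB_\infty$.
\end{lemma}

\begin{proof}
Let $X\in\cB_n$ be a stage. We first lift it to $\cB_{n+1}$. Let $D$ be the algebra obtained from $U_n\otimes_{U_{n+1}}U_1$ by discarding the weights below $-n$. It has an augmentation $D\to U_1$ with fiber $\Sigma U_1(-n)$, and inspection of each weight shows that
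\[
U_{n+1}\simeq U_n\times_DU_1.
\]
Put $X_D=X\otimes_{U_n}D$. Restricting along $U_1\to D$, we have a cofiber sequence
\[
\Sigma\bar X(-n)\to X_D\to\bar X
\]
in $\cB_1$. Its boundary map is an Ext class of degree $n+2\geq5$ between objects of $\cA$, so it vanishes by Proposition~\ref{prop:bounds}. Choose a section $\bar X\to X_D$. The induced map $\bar X\otimes_{U_1}D\to X_D$ is an equivalence after applying $-\otimes_DU_1$, and hence is an equivalence. Define
\[
X'=X\times_{X_D}\bar X\in\cB_{n+1}.
\]

Let $Y_n$, $Y_D$, and $Y_1$ be the cofibers of the maps from the three base changes of $X'$ to $X$, $X_D$, and $\bar X$. They are bounded below, and they satisfy
\[
Y_n\otimes_{U_n}D\simeq Y_D\simeq Y_1\otimes_{U_1}D,\qquad Y_n\times_{Y_D}Y_1=0.
\]
The first condition gives $\bar Y_n\simeq Y_1$, so $Y_n$ and $Y_1$ have the same connectivity. The second gives $Y_n\simeq\Sigma Y_1(-n)$. Hence both vanish, and $X'$ is a stage lifting $X$.

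Repeating the construction gives a tower of stages whose layers $\bar X(-k)$ are $k$-connective. The tower is thus eventually constant in each degree. Its limit is connective and torsion, and the limit commutes with extension of scalars along maps of connective rings. So the limit is a stage in $\cB_\infty$ which lifts $X$.
\end{proof}

\begin{theorem}\label{thm:window}
Let $m\geq6$.
\begin{enumerate}
\item Let $X\in\cG^w_\infty$ be a stage, and let $Y\in\cG^w_\infty$ have amplitude $[-e,0]$. Then
\[
\pi_j\Map(X,Y)\to\pi_j\Map_{\cG^w_m}(X/\tau^m,Y/\tau^m)
\]
is an isomorphism for $j\leq m-e-w-5$.
\item Reduction modulo $\tau^m$ identifies $h_{m-5}\cG(\bR)$ with the homotopy $(m-5)$-category of stages in $\cG^1_m$.
\end{enumerate}
\end{theorem}

\begin{proof}
On the two terms of \eqref{eq:maps}, reduction has fibers
\[
\map(X,Y(-m))\qquad\text{and}\qquad\map(\varphi^*X,LY(w-m)).
\]
By Lemma~\ref{lem:estimates}(1), these are $(m-e-4)$-connective and $(m-e-w-3)$-connective. So the fiber of the map of mapping spectra is $(m-e-w-4)$-connective. This proves (1).

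Taking $e=0$ and $w=1$, and using Proposition~\ref{prop:realize}, we get full faithfulness in (2). Given a stage in $\cG^1_m$, lift its underlying module to a stage $X\in\cB_\infty$ by Lemma~\ref{lem:lift}. The obstruction to lifting the Frobenius lies in $\pi_{-1}\map(\varphi^*X,LX(1-m))$. This spectrum is $(m-4)$-connective, so the obstruction vanishes.
\end{proof}

\section{Comparison with cyclotomic spectra}\label{sec:comparison}

Two steps remain in the proof of Theorem~\ref{thm:main}. We identify $\Cyc$ with $\cG(\bR^{\tp})$, and we show that our two diagrams agree modulo $\tau^{2p-2}$.

\subsection{Descent for cyclotomic modules}

\begin{theorem}\label{thm:descent}
The functor $M\mapsto(M\otimes_{\THH(\Z)}E^\bullet)^{h\T}$, with the tensor product $p$-completed, induces an equivalence $\Cyc\simeq\cG(\bR^{\tp})$ which preserves tensor products.
\end{theorem}

\begin{proof}
Write $M^q=M\otimes_{\THH(\Z)}E^q$. By Lemma~\ref{lem:algebroid}(1), the functor $M\mapsto M^\bullet$ identifies $p$-complete $\THH(\Z)$-modules with cartesian $p$-complete $E^\bullet$-modules. Passing to the limit over $B\T$ gives the same statement for modules with circle action.

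Let $\lambda$ be the standard character of $\T$. As $E^q$ is even, we have Thom isomorphisms for its powers. For an equivariant $E^q$-module $W$, the cofiber sequences $(\T/C_n)_+\to S^0\to S^{\lambda^n}$ then give the usual formulas
\begin{equation}\label{eq:euler}
W^{h\T}/t\simeq W,\qquad W^{t\T}\simeq W^{h\T}[t^{-1}],\qquad W^{t\T}\otimes_{P^q}(E^q)^{tC_p}\simeq W^{tC_p}.
\end{equation}
View $(-)^{h\T}$ as a functor from $p$-complete equivariant $E^q$-modules to $(p,t)$-complete $R^q$-modules. By the first formula, it is conservative and preserves colimits. It also preserves the unit. It is therefore an equivalence, inverse to extension of scalars along $R^q\to E^q$. In particular, it is symmetric monoidal and compatible with cofaces.

The first formula, applied to $TE^q$, gives $(E^q)^{tC_p}=P^q/\varphi(t)$. By \eqref{eq:euler}, the natural map $\can^*W^{h\T}\to(TW)^{h\T}$ is then an equivalence modulo $(p,\varphi(t))$. Its target is complete, so
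\[
(\can^*W^{h\T})^\wedge\simeq(TW)^{h\T}.
\]
This map is lax symmetric monoidal. We have now identified $\cG(\bR^{\tp})$ with the category of $p$-complete equivariant $\THH(\Z)$-modules $M$ equipped with a map $M\to\Tot T(M^\bullet)$. It remains to show that $TM\to\Tot T(M^\bullet)$ is an equivalence.

Let $J$ be the fiber of $\THH(\Z)\to E^0$. The fiber of $M\to\Tot_{n-1}M^\bullet$, formed using the full \v Cech nerve, is $J^{\otimes n}\otimes M$. As $T$ is exact, it suffices to show that $J^{\otimes5}\otimes M\to M$ is equivariantly null for every $M$. The map $J\otimes M\to M$ becomes null after tensoring with $E^0$. The corresponding map of stages $X'\to X$ in $\cB_\infty$ is therefore zero modulo $\tau$, and so it factors through $X(-1)$. A composite of five such maps factors through $X(-5)$. By Lemma~\ref{lem:estimates}(1), every map from a stage to $X(-5)$ is null.
\end{proof}

The last paragraph shows that the $\Tot$ tower of $M^\bullet$ is pro-constant, so that every exact functor preserves this totalization.

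\subsection{Adams operations}

From now until Section~\ref{sec:sharp}, we assume that $p\geq5$ and put $m=2p-2$. Let $\mu\subset\Z_p^\times$ be the group of roots of unity, and let $\chi$ be its tautological character.

\begin{definition}
A $U_\infty$-module $X$ with an action of $\mu$ is \emph{pure} if $X/\tau$ vanishes in odd weights and $\mu$ acts on $\pi_*(X/\tau)_{2i}$ through $\chi^i$ for every $i$.
\end{definition}

\begin{lemma}\label{lem:pure}
For pure $X$ there is an equivalence of $U_m$-modules
\[
X/\tau^m\simeq(X/\tau)\otimes_{\bS_p}U_m
\]
which is the identity modulo $\tau$. It is natural and lax symmetric monoidal, so it applies to any equivariant diagram of pure commutative algebras and pure modules over them.
\end{lemma}

\begin{proof}
The higher homotopy groups of $GL_1\bS_p$ are $p$-groups, so $\chi$ lifts uniquely to a map of infinite loop spaces $\mu\to GL_1\bS_p$. Hence $i\mapsto\bS_p(\chi^{-i})$ is a symmetric monoidal functor from $\Z$ to $\bS_p$-modules with $\mu$-action, trivialized on underlying modules. For a graded $\bS_p$-module $X$ with $\mu$-action, set
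\[
X^\flat_{2i}=\big(X_{2i}\otimes\bS_p(\chi^{-i})\big)^{h\mu},\qquad X^\flat_{2i+1}=0.
\]
This is a lax symmetric monoidal functor with a lax symmetric monoidal map $X^\flat\to X$. In weight $2i$, that map is the inclusion of the $\chi^i$-eigenspace. For the trivial action on $U_\infty$, we get $U_\infty^\flat=\bS_p[\tau^m]$.

For a $U_\infty$-module $X$, consider the resulting map
\[
X^\flat\otimes_{U^\flat_\infty}U_\infty\to X.
\]
Modulo $\tau$, its source is $X^\flat/\tau^m$, which in weight $2i$ is the $\chi^i$-eigenspace of $X_{2i}/X_{2i+m}$. If $X$ is pure, then $\mu$ acts on the layers of this quotient through the distinct characters $\chi^i,\dots,\chi^{i+p-2}$. So the map is an equivalence modulo $\tau$, and hence modulo $\tau^m$.

Discarding the weights $\leq-m$ turns $U_\infty^\flat$ into $\bS_p$, so the algebra map $U^\flat_\infty\to U_m$ factors canonically through $\bS_p$. Therefore
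\[
X/\tau^m\simeq X^\flat\otimes_{U_\infty^\flat}U_m\simeq(X^\flat\otimes_{U^\flat_\infty}\bS_p)\otimes_{\bS_p}U_m\simeq(X/\tau)\otimes_{\bS_p}U_m.\qedhere
\]
\end{proof}

For a commutative ring $B$, the group $\Z_p^\times$ of automorphisms of $\T^\wedge_p$ acts naturally on $\THH(B)=(B\otimes\T^\wedge_p)^\wedge_p$. The Frobenius is equivariant for this action. Indeed, it is determined by the Tate diagonal through the universal property of $\THH(B)$. The Tate diagonal is equivariant for the automorphisms of $C_p$, since it is the unique lax symmetric monoidal transformation of its type \cite[\S\S III.3, IV.2]{NS}. We therefore get an action on the diagram $\TC^-(B)\rightrightarrows\TP(B)$. When $B$ is quasisyntomic, $\gamma\in\Z_p^\times$ acts as $\gamma^i$ on the $i$th motivic graded piece of both spectra \cite[\S9.4]{BMS}.

\begin{corollary}\label{cor:split}
There is an equivalence $\bR^{\tp}_m\simeq\bR^{\alg}_m$ of diagrams of commutative $U_m$-algebras which is the identity modulo $\tau$. In particular, the two diagrams have the same categories $\cG^w_m$, with the same stages.
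\end{corollary}

\begin{proof}
The motivic filtrations of $R^q$ and $P^q$ are their double-speed Whitehead filtrations, so $\nu\bR^{\tp}$ is a diagram of pure algebras. Moreover, $\nu\bR^{\alg}=(\nu\bR^{\tp}/\tau)\otimes_{\bS_p}U_\infty$. Now apply Lemma~\ref{lem:pure}. The equivalence preserves $t$, since $t$ is determined by its reduction modulo $\tau$.
\end{proof}

\subsection{The equivalence}

Theorem~\ref{thm:descent}, Theorem~\ref{thm:window}(2), and Corollary~\ref{cor:split} give equivalences
\[
h_{2p-7}\Cyc\xrightarrow{\ \simeq\ }h_{2p-7}\{\text{stages in }\cG^1_m\}\xleftarrow{\ \simeq\ }h_{2p-7}\Gauge.
\]
We define $\theta$ to be the resulting equivalence from left to right. The following criterion lets us compute it using filtrations other than the Whitehead tower.

\begin{proposition}\label{prop:recognition}
Let $Y$ and $Y'$ be objects of $\cG^w_\infty$ for the diagrams $\bR^{\tp}$ and $\bR^{\alg}$, respectively. Suppose that they have amplitude $[d-e,d]$, where $e+w\leq2p-7$. Then an equivalence $Y/\tau^m\simeq Y'/\tau^m$ naturally determines an isomorphism $\theta|Y|\cong|Y'|$.
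\end{proposition}

\begin{proof}
Twisting does not change realizations, so we may assume that $d=0$. Let $M\in\Cyc$, and let $X$ and $X'$ be the stages corresponding to $M$ and $\theta M$. Thus $X/\tau^m\simeq X'/\tau^m$. We view them as objects of $\cG^w_\infty$ by composing their Frobenius maps with $\tau^{w-1}$. Proposition~\ref{prop:realize} and Theorem~\ref{thm:window}(1) give bijections
\[
[M,|Y|]\cong[X/\tau^m,Y/\tau^m]\cong[X'/\tau^m,Y'/\tau^m]\cong[\theta M,|Y'|].
\]
They are natural in $M$, so the Yoneda lemma applies.
\end{proof}

Here is a source of examples. Let $Z$ be a $\nu R$-module with a map $\varphi^*Z\to\can^*Z$, and suppose that $\Gamma Z$ is cartesian. As in Lemma~\ref{lem:torsion}, the composite $\varphi^*\Gamma Z\to\can^*Z\to LZ$ lifts uniquely to $L\Gamma Z$. Composing with $\tau$ makes $\Gamma Z$ an object of $\cG^1_\infty$. This construction commutes with realization and with reduction modulo $\tau^m$.

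\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $Z=\nu R$ for each of the two diagrams. Since $(t,p)$ is regular, $\Gamma\nu R$ has amplitude $[-2,-2]$. Proposition~\ref{prop:recognition} gives $\theta\THH(\Z)\cong\cO$.

Since $2p-7\geq2$, it remains to observe that the homotopy $2$-category of a stable $\infty$-category determines the triangulation. The suspension is characterized by $[\Sigma X,W]\cong\pi_1\Map(X,W)$. For $f\colon X\to Y$, consider the sequence
\[
\pi_1\Map(X,W)\to\pi_0\fib\big(\Map(Y,W)\to\Map(X,W)\big)\to\pi_0\Map(Y,W).
\]
It depends only on the $1$-truncations of the mapping spaces. As a functor of $W$, it is corepresented by the maps $Y\to\operatorname{cofib}(f)\to\Sigma X$ which complete $f$ to an exact triangle.
\end{proof}

\section{Algebraic models for $\TC$ and $\TR$}\label{sec:applications}

We now prove Theorem~\ref{thm:properties}. Part (1) is immediate from Theorem~\ref{thm:main}, since
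\[
\TC_n(M)=[\Sigma^n\THH(\Z),M]\cong[\Sigma^n\cO,\theta M]=H_n\Syn(\theta M).
\]
Part (4) follows from the next result, because $\THH$ is symmetric monoidal.

\begin{proposition}
If $p\geq7$, there is a natural isomorphism $\theta(M\otimes N)\cong\theta M\otimes\theta N$.
\end{proposition}

\begin{proof}
The objects $Q$ and $Q/u^j$ have flat dimension at most $3$ in each cosimplicial degree. By Lemma~\ref{lem:test}, so does every object of $\cA$. As $L$ is lax monoidal, the tensor product of two stages in $\cG^1_\infty$ is therefore an object of $\cG^2_\infty$ of amplitude $[0,3]$. Tensor products commute with realization and reduction. Apply Proposition~\ref{prop:recognition} with $e=3$ and $w=2$.
\end{proof}

\subsection{Smooth schemes}

Part (3) is a special case of the following statement.

\begin{theorem}\label{thm:smooth}
Let $\fX$ be a quasi-compact separated smooth scheme over $\Z$ or $\Z_p$. Suppose that $H^b(\fX_{\F_p},\Omega^a)=0$ whenever $a+b>2p-8$. Then $\theta\THH(\fX)$ is naturally isomorphic to the $(p,t)$-completion of
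\[
\bigoplus_{i\in\Z}\cN^{\geq i}\Pris_{\fX\otimes S^\bullet}\{i\}[2i],
\]
with its prismatic Frobenius.
\end{theorem}

\begin{proof}
Put $e=2p-8$. Let $Z^q$ and $\tilde Z^q$ be the motivic filtrations of $\TC^-(\fX\otimes S^q)$ and $\TP(\fX\otimes S^q)$, indexed so that the $i$th step sits in weights $2i-1$ and $2i$. They are complete and exhaustive, and the realization of $(Z/\tau)\otimes_{\bS_p}U_\infty$ is the displayed sum \cite[Theorem 1.12]{BMS}. The Adams operations make $Z\rightrightarrows\tilde Z$ a diagram of pure modules over $\nu\bR^{\tp}$.

The quotient $Z^q/(t,\tau)$ is the associated graded of the motivic filtration on $\THH(\fX\otimes S^q)$. For $q=0$, its part of weight $2i$ has a finite filtration whose layers are the $p$-completions of $R\Gamma(\fX_S,\Omega^a_{\fX_S/S})[2i-a]$ for $0\leq a\leq i$ \cite[\S7]{BMS}. So $Z^0/(p,t,\tau)$ lies in degrees $[-e,0]$.

We claim that $Z/(p,t,\tau)$ is cartesian. By Zariski descent we may assume that $\fX$ is affine. Choose a quasisyntomic cover of the completion of $\fX_S$ by a quasiregular semiperfectoid ring, and let $B^\bullet$ be its \v Cech nerve. Then $Z^q/(p,t,\tau)$ is the totalization of
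\[
\pi_*\THH(B^\bullet\otimes_SS^q)/p\cong\big(\pi_*\THH(B^\bullet)/p\big)\otimes_{Q^0}Q^q.
\]
The claim follows from the flatness of $Q^q$ over $Q^0$.

As $Z$ is complete with respect to $p$, $t$, and $\tau$, it is $(-e)$-connective. Hence $\Gamma Z$ is cartesian. Its reduction modulo $\tau$ is a filtered colimit of extensions of internal shifts of $\Sigma^{-2}Z/(p,t,\tau)$, so $\Gamma Z$ has amplitude $[-e-2,-2]$. We also have $\tilde Z/\tau=(Z/\tau)[t^{-1}]$. Thus $\can^*Z\to\tilde Z$ is a map of bounded below objects which is an equivalence modulo $\tau$, and so it is an equivalence.

The Frobenius now makes $\Gamma Z$ an object of $\cG^1_\infty$ which realizes to $\THH(\fX)$. The same construction applies to $(Z/\tau)\otimes_{\bS_p}U_\infty$ over $\nu\bR^{\alg}$. By Lemma~\ref{lem:pure}, the two objects agree modulo $\tau^m$. Apply Proposition~\ref{prop:recognition} with $w=1$.
\end{proof}

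The hypothesis holds for every $\fX$ of relative dimension at most $p-4$, and $\THH(\fX)$ depends only on the dg category of perfect complexes.

\begin{corollary}
For smooth proper schemes over $\Z_p$ of relative dimension at most $p-4$, the periodic $F$-gauge of Theorem~\ref{thm:smooth} is a derived invariant.
\end{corollary}

Big $\TR$ of a bounded below cyclotomic spectrum is corepresented by the reduced $\THH$ of $\bS[x]$ \cite{BM,McCandless}. Since Theorem~\ref{thm:smooth} applies to the affine line for all $p\geq5$, we obtain the following.

\begin{corollary}
Let $\tilde\cH(\mathbb A^1)$ be the gauge given by the reduced prismatic cohomology of the affine line. For every ring $A$, the homotopy groups of the $p$-completed big $\TR$ of $A$ are naturally isomorphic to the homology of $\map_{\Gauge}(\tilde\cH(\mathbb A^1),\cH(A))$.
\end{corollary}

\subsection{The fixed points of $\THH$}

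We turn to part (2). For $j\geq0$, consider the cosimplicial commutative ring spectra
\[
R_{[j]}=(E^\bullet)^{hC_{p^j}},\qquad P_{[j]}=\big((E^\bullet)^{tC_p}\big)^{hC_{p^j}}\simeq(E^\bullet)^{tC_{p^{j+1}}};
\]
the equivalence is \cite[Lemma II.4.1]{NS}. As in \eqref{eq:euler}, we have $R_{[j]}=R/e_j$ and $P_{[j]}=P/\varphi(e_j)=P/e_{j+1}$, where $e_j$ is the Euler class of $\lambda^{p^j}$. By induction, $e_j$ is a unit multiple of
\[
t\,\tilde\xi\,\varphi(\tilde\xi)\cdots\varphi^{j-1}(\tilde\xi).
\]
Up to a unit it is congruent to $p^jt$ modulo $t^2$, so it is a nonzerodivisor. Hence these rings are even and their Whitehead towers are pure. We add them to the diagram $\bR^{\tp}$, along with the natural maps among them, and we add their homotopy rings to $\bR^{\alg}$. Corollary~\ref{cor:split} holds for the enlarged diagrams, with the same proof.

\begin{definition}
For a complete object $N\in\cG(\bR)$, let $tr^{r+1}(N)$ be the homotopy equalizer of the two maps
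\[
\prod_{j=0}^r\Tot\big(N\otimes_RR_{[j]}\big)\rightrightarrows\prod_{j=0}^{r-1}\Tot\big((\can^*N)^\wedge\otimes_PP_{[j]}\big)
\]
whose $j$th components are $\varphi$ on the $j$th factor and $\can$ on the $(j+1)$st factor. The Restriction omits the last factors. The Frobenius omits the first factors and applies the quotient maps $R_{[j+1]}\to R_{[j]}$ and $P_{[j+1]}\to P_{[j]}$ to the others.
\end{definition}

\begin{theorem}
For bounded below $M\in\Cyc$, there are natural isomorphisms $\TR^r_*(M)\cong H_*\,tr^r(\theta M)$, compatible with Restriction and Frobenius.
\end{theorem}

\begin{proof}
For the topological diagram, the factors in the definition are $M^{hC_{p^j}}$ and $(M^{tC_p})^{hC_{p^j}}$, because the $\Tot$ tower of $M^\bullet$ is pro-constant. The equalizer is then $\TR^{r+1}(M)$ by \cite[Theorem II.4.10]{NS}. We must compare the values of $tr^{r+1}$ for the two diagrams.

Let $X\in\cG^1_\infty$ be a stage. Apply the same formula to the completion of $X$, using the Whitehead towers of the rings. In doing so, twist the second product by $(1)$ and compose $\can$ with $\tau$. This defines a filtered spectrum $\Phi(X)$. The quotient $\Phi(X)/\tau^m$ is a functor of $X/\tau^m$, and it is the same functor for both diagrams.

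Let $\mathbf 1=\Gamma\nu R$, so that $\mathbf 1(-2)$ is a stage. In weight $i$, the factors defining $\Phi(X)$ are
\[
\map\big(\mathbf 1,(X/e_j)(-i)\big)\qquad\text{and}\qquad\map\big(\varphi^*\mathbf 1,L(X/e_{j+1})(1-i)\big).
\]
The objects $X/e_j$ have amplitude $[0,1]$. By Lemma~\ref{lem:estimates}, these filtered spectra are bounded below and realize to the factors of $tr^{r+1}|X|$. By Proposition~\ref{prop:bounds}, their reductions modulo $\tau$ lie in degrees $[-2,3]$. Hence $\Phi(X)/\tau$ lies in degrees $[-3,3]$. As $m\geq8$, it follows that
\[
\pi_n\,tr^{r+1}|X|\cong\pi_n\Phi(X)_{n-3}\cong\pi_n\big(\Phi(X)/\tau^m\big)_{n-3}.
\]
The right side is the same for the stages of $M$ and of $\theta M$. All of these identifications commute with the two operators.
\end{proof}

\section{Obstructions to a stronger statement}\label{sec:sharp}

We close by showing that the first $p$-torsion class in the stable stems limits any algebraic model. The argument at the prime $2$ is the standard test for a triangulated category to be algebraic; see \cite{Schwede}.

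\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Suppose that $p$ is odd. The mapping spaces of $\mathcal D$ are products of Eilenberg--Mac Lane spaces. On each of them, composition with $\alpha_1\in\pi_{2p}(S^3)$ is therefore the zero map $\pi_3\to\pi_{2p}$. This operation depends only on $h_{2p+1}$. It is nonzero on
\[
\Map_{\Cyc}(\THH(\Z),\Sigma^3\THH(\Z))=\Omega^\infty\Sigma^3\TC(\Z),
\]
because $\alpha_1$ has nonzero image in $\TC_{2p-3}(\Z)$ \cite{BoM}.

Suppose that $p=2$. For any object $X$ of $\mathcal D$, the identity of $X/2=X\otimes_\Z\Z/2$ is killed by $2$. On the other hand,
\[
[\Sigma^2\THH(\Z),\THH(\Z)/2]=\pi_2(\TC(\Z)/2)\cong K_2(\Z_2;\Z/2)
\]
by \cite{HM}. Twice the identity of the mod $2$ Moore spectrum is the composite of the Bockstein, multiplication by $\eta$, and reduction. So if $x$ is a class in this group with Bockstein $\eta$, then $2x$ is the reduction of $\eta^2=\{-1,-1\}$. This is nonzero, since the $2$-adic Hilbert symbol $(-1,-1)$ equals $-1$. Hence $2$ does not kill the identity of $\THH(\Z)/2$ in $\Cyc$.
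\end{proof}

\end{document}
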